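\documentclass[reqno]{amsart}
\usepackage{amsthm, amsmath, amsfonts, amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}
\usepackage[margin=1in]{geometry}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\inrad}{inrad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\title{Exotic spheres with injectivity radius almost equal to the diameter}
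\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A Riemannian homotopy sphere whose injectivity radius equals its diameter is a round sphere. We show that this rigidity is not stable: every homotopy sphere of dimension $n\geq 5$ has metrics for which the ratio of the two is arbitrarily close to $1$. We also show that every closed manifold has metrics whose injectivity radius is more than half the diameter and arbitrarily close to the radius. All of these metrics have sectional curvature at most $1$ and injectivity radius at least $\pi$.
\end{abstract}
\maketitle

\section{Introduction}
Every closed connected Riemannian manifold satisfies
\[
\inj(M)\leq \rad(M)\leq \diam(M),
\]
where $\inj(M)$ is the injectivity radius and $\rad(M)=\min_p\max_q d(p,q)$ is the radius. If $\inj(M)=\rad(M)$, then $M$ has the cohomology ring of a compact rank one symmetric space \cite[Chapters 5 and 7]{Bes}. If $\inj(M)=\diam(M)$, then $M$ is called a Blaschke manifold. By work of Green, Berger, Kazdan, Weinstein, and Yang, a Blaschke manifold homeomorphic to a sphere is a round sphere \cite{Bes,Yang}; see also \cite{Ber}. These theorems make no assumption on curvature, and they lead to the following pinching problem.

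\begin{question}
Let $M^n$ be a closed Riemannian manifold. If $\inj(M)/\diam(M)$ is close enough to $1$, depending only on $n$, must $M$ be diffeomorphic to a compact rank one symmetric space? More generally, which manifolds are excluded by a lower bound on this ratio?
\end{question}

The closest earlier work is that of Durumeric \cite{Dur}, who obtained topological restrictions when the ratio is close to $1$ in terms of a lower bound for the sectional curvature. If volume takes the place of diameter, then no curvature bound is needed. Croke \cite{Cro} proved that $M$ is homeomorphic to a sphere when $\vol(M)/\inj(M)^n$ is close to its value on the round sphere, and any upper bound on this quantity leaves only finitely many homotopy types \cite{Yam,GPW}. In the other direction, a construction of Weinstein \cite{Wei} gives, on any closed manifold, a metric for which the cut locus of one point is at almost constant distance from that point, but it does not control the injectivity radius at other points. Gromov, Buser and Gromoll \cite{BG}, and Bavard \cite{Bav} built $3$-manifolds with $\sec\leq 1$ and arbitrarily small diameter; these have short closed geodesics.

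We show that the first part of the question has a negative answer, even under an upper curvature bound.

\begin{mainthm}\label{t: spheres}
Let $\Sigma$ be a smooth homotopy sphere of dimension $n\geq 5$ and let $\eps>0$. Then $\Sigma$ has a Riemannian metric with
\[
\sec\leq 1,\qquad \inj(\Sigma)\geq \pi,\qquad \diam(\Sigma)\leq \pi+\eps.
\]
\end{mainthm}

Thus on an exotic sphere, for instance one of Milnor's $7$-spheres \cite{Mil}, the supremum of $\inj/\diam$ is $1$ and is not attained. Theorem \ref{t: spheres} is the simplest case of an estimate that holds for all closed manifolds.

\begin{mainthm}\label{t: handles}
Let $M$ be a closed connected smooth manifold of dimension $n\geq 2$. Consider a handle decomposition of $M$ with one $0$-handle and one $n$-handle, and let $\mu\geq1$ be the number of handles of index at least $2$. Then for every $\eps>0$ there is a Riemannian metric on $M$ with
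\[
\sec\leq 1,\qquad \inj(M)\geq\pi,\qquad \rad(M)\leq\pi+\eps,\qquad \diam(M)\leq \left(2-2^{-\mu}\right)\pi+\eps.
\]
If there are no $1$-handles, then the last bound improves to $\left(2-2^{1-\mu}\right)\pi+\eps$.
\end{mainthm}

It follows that the inequality $\inj/\diam>\frac12$ excludes no manifold. It also follows that if the diameter in the question is replaced by the radius, then pinching arbitrarily close to $1$ says nothing about the topology.

\begin{maincor}\label{c: all}
For every $\eps>0$, every closed connected smooth manifold $M$ of dimension $n\geq2$ has a Riemannian metric with
\[
\diam(M)<2\inj(M)\qquad\text{and}\qquad \rad(M)\leq(1+\eps)\inj(M).
\]
If $n=2$, one can also arrange that $\diam(M)\leq\left(\frac32+\eps\right)\inj(M)$.
\end{maincor}

Two things are not decided here. We do not know whether $\inj/\diam$ close to $1$ forces the \emph{homotopy type} of a compact rank one symmetric space, and we do not know whether the constant $2$ is optimal.

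Our main tool is Proposition \ref{p: attach}. It attaches a handle of any index to a manifold with convex boundary and $\sec\leq1$, keeps both properties, and creates no closed geodesic much shorter than $2\pi$. The handle is thin, and its core is a spindle of length about $\pi$ with a very large equator. If the attaching sphere passes through a fine net, then the tip of the spindle is within about $\pi$ of every point. The handle therefore provides a shortcut between all pairs of points at once, and it changes a bound $\Delta\leq 2\pi$ for the diameter into $\pi+\Delta/2$, up to a small error.

Several of the ingredients have precedents. Changing the metric on the cross-section of a rapidly expanding collar is how Farrell and Jones \cite{FJ} inserted exotic spheres into hyperbolic manifolds. The spindle is a smoothing of the spherical suspension of a large sphere, which is $\mathrm{CAT}(1)$ by Berestovskii's theorem \cite[Theorem II.3.14]{BH}. For index one, our gluing is a version of the boundary connected sum of conformally compact manifolds, as in \cite{MP}. The use of a disc that comes close to every point goes back to \cite{Wei}.

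\section{Background}
We fix notation and state the standard results that we use. All manifolds and metrics are smooth, and distances in a manifold with boundary are intrinsic. A closed geodesic is a nonconstant periodic geodesic. We write $\ell(W)$ for the infimum of the lengths of the closed geodesics of $W$, with $\ell(W)=\infty$ if there are none, and $\inrad(W)=\max_x d(x,\partial W)$. A subset is $\eta$-dense if every point is within distance $\eta$ of it. The closed unit ball in $\mathbb{R}^m$ is $\bB^m$.

For a metric $dr^2+g_r$, the shape operator of a level set of $r$ is $A=\frac12g_r^{-1}\partial_rg_r$, and $\Hess r=g_r(A\,\cdot,\cdot)$. We call the level set strictly convex if $A>0$. For a boundary, $r$ is taken to increase outward.

\begin{deff}
A compact Riemannian manifold is admissible if $\sec\leq1$ and its boundary is strictly convex or empty.
\end{deff}

The injectivity radius will be estimated by Klingenberg's lemma.

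\begin{theorem}[\cite{Kli}]\label{t: Kli}
If $M$ is closed and $\sec\leq1$, then $\inj(M)\geq\min\{\pi,\ell(M)/2\}$.
\end{theorem}

Next we recall some facts about warped products \cite[Section 7]{BO}. Let $H$ be hyperbolic space of curvature $-k^2$; we allow $H$ to be a line or a point. Let $\tau$ be the distance from a point $o\in H$ and let $c=\cosh k\tau$, so that $\Hess c=k^2c\,g_H$ and $|\nabla c|^2=k^2(c^2-1)$.

\begin{lemma}\label{l: warped}
Let $(D,g_D)$ be a Riemannian manifold, and give $H\times D$ the metric $G=g_H+c^2g_D$.
\begin{enumerate}
\item If $\sec_{g_D}\leq1$ or $\dim D=1$, then $\sec_G\leq1$.
\item The projection to $D$ is $1$-Lipschitz. It sends a geodesic either to a geodesic with a regular parametrization or to a point. In the second case the original geodesic is a geodesic of $H$.
\item If $w$ is a function on $D$ and $F=cw$, then
\[
\Hess_G F=k^2F\,G+c\left(\Hess_{g_D}w-k^2w\,g_D\right).
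\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take a $G$-orthonormal basis of a plane, and let $V,V'$ be the $D$-components of its two vectors. The curvature formula of \cite{BO} gives the sectional curvature of the plane as
\[
-k^2+c^{-2}\left(\sec_{g_D}(V,V')+k^2\right)|V\wedge V'|_G^2.
\]
Since $c\geq1$ and $|V\wedge V'|_G\leq1$, this proves (1). Item (2) follows from $c\geq 1$ and the geodesic equations of a warped product. For (3), the Hessian of $F$ is $w\Hess c=k^2Fg_H$ on $TH$, its mixed components vanish, and on $TD$ it is $c\Hess_{g_D}w+cw|\nabla c|^2g_D$.
\end{proof}

Finally, we use the elementary theory of handles \cite[Chapters VI and VII]{Kos}. Attaching a $j$-handle to $W^n$ along an embedding $\bS^{j-1}\times\bB^{n-j}\subset\partial W$ can be described as follows. Remove a tubular neighborhood of the attaching sphere in $W$, which is a bundle of half-balls. Its frontier is identified with $\bS^{j-1}\times\bB^{n-j}$ by the framing, and one glues $\bB^j\times\bB^{n-j}$ to this frontier. Isotopic embeddings give diffeomorphic manifolds. Every closed connected manifold has a handle decomposition with one $0$-handle and one $n$-handle, and the handles of any decomposition can be attached in order of increasing index.

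\section{Proof of the Main Results}
We first put a convex boundary into a standard form and construct the cores of the handles. We then carry out the gluing.

\subsection{Collars and spindles}
Let $(W,g)$ be admissible, with boundary $N\neq\emptyset$. For small $a>0$, the $2a$-neighborhood of the boundary is a collar $N\times[0,2a]$, with $\partial W=N\times\{2a\}$, on which $g=dr^2+g_r$ and all level sets are strictly convex. We put
\[
W^-=W\setminus\left(N\times(0,2a]\right).
\]
Since $g_r$ increases with $r$, the retraction $W\to W^-$ along the $r$-lines is $1$-Lipschitz.

\begin{lemma}\label{l: collar}
Fix such an $a$, and let $h$ be any Riemannian metric on $N$. For all sufficiently large $k$ there is an admissible metric $\hat g$ on $W$ with the following properties.
\begin{enumerate}
\item $\hat g=g$ on $W^-$, and $\hat g=dr^2+\hat g_r$ on the collar.
\item $\hat g_r=e^{2k(r-a/4)}h$ for $r\in[a,2a]$.
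\item Every closed geodesic of $\hat g$ lies in $W^-$, and so is a closed geodesic of $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth path of metrics $\gamma_r$ on $N$ with $\gamma_r=g_r$ for $r\leq a/2$ and $\gamma_r=h$ for $r\geq a$. Let $R$ and $A$ be the curvature tensor and shape operator of $dr^2+\gamma_r$. Choose a smooth convex function $\phi$ that vanishes near $0$ and equals $r-a/4$ for $r\geq a/2$. Set $u=k\phi$ and $\hat g_r=e^{2u}\gamma_r$. Then $u,u',u''\geq0$, items (1) and (2) hold, and the new shape operator is $\hat A=A+u'I$.

Every plane tangent to the collar has a $\hat g$-orthonormal basis
\[
e^{-u}X,\qquad \cos\theta\,\partial_r+\sin\theta\,e^{-u}Y,
\]
where $X,Y\in TN$ are $\gamma_r$-orthonormal. (If $n=2$, then $\theta=0$ and $Y$ is omitted.) Let $A_\sigma$ be the $2\times2$ matrix of $\gamma_r(A\,\cdot,\cdot)$ in the basis $X,Y$. By the Riccati, Codazzi, and Gauss equations,
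\begin{align*}
\hat R\left(e^{-u}X,\partial_r,\partial_r,e^{-u}X\right)&=R(X,\partial_r,\partial_r,X)-u''-(u')^2-2u'\gamma_r(AX,X),\\
\hat R\left(e^{-u}X,e^{-u}Y,\partial_r,e^{-u}X\right)&=e^{-u}R(X,Y,\partial_r,X),\\
\hat R\left(e^{-u}X,e^{-u}Y,e^{-u}Y,e^{-u}X\right)&=e^{-2u}\left(R(X,Y,Y,X)+\det A_\sigma\right)-\det\left(A_\sigma+u'I\right).
\end{align*}
With $Z=\cos\theta\,\partial_r+e^{-u}\sin\theta\,Y$, the sectional curvature of the plane is therefore
\begin{equation}\label{e: sec}
\begin{split}
R(X,Z,Z,X)&-\cos^2\theta\left(u''+(u')^2+2u'\gamma_r(AX,X)\right)\\
&-\sin^2\theta\left(\left(1-e^{-2u}\right)\det A_\sigma+u'\tr A_\sigma+(u')^2\right).
\end{split}
\end{equation}
In the metric $dr^2+\gamma_r$, the vector $Z$ is orthogonal to $X$ and has length at most $1$.

For $r\leq a/2$ this metric is $g$. So the first term of \eqref{e: sec} is at most $1$, and both brackets are nonnegative because $A>0$. For $r\geq a/2$ we have $u'=k$ and $u''=0$, so \eqref{e: sec} is at most $C+Ck-k^2$, with $C$ independent of $k$. Hence, for large $k$, we have $\sec_{\hat g}\leq1$ and $\hat A>0$ on the whole collar.

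If a closed geodesic met $\{r>0\}$, then $r$ would have a maximum along it. At that point its velocity $V$ would be tangent to a level set, and the second derivative of $r$ would be $\hat g_r(\hat AV,V)>0$. This is impossible, and (3) follows.
\end{proof}

Let $h_S$ denote the unit round metric on $S=\bS^{j-1}$. A chord of a manifold with boundary is a nonconstant geodesic segment that meets the boundary exactly at its endpoints.

\begin{lemma}[Spindles]\label{l: spindle}
Let $j\geq2$, $\delta\in(0,1)$, $k\geq8/\delta$, and $b\geq1$. There is a smooth metric $g_D=dt^2+f(t)^2h_S$, $t\in[0,T]$, on the $j$-disc $D$, with boundary $t=0$ and center $t=T$, such that:
\begin{enumerate}
\item $f(t)=be^{kt}$ near $t=0$, and $f'>0$ on $[0,1]$;
\item $\sec_{g_D}\leq1$ and $T\leq\pi+\delta$;
\item every chord, and every closed geodesic in the interior, has length at least $2\pi-2\delta$.
\end{enumerate}
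\end{lemma}
\begin{proof}
The sectional curvatures lie between $-f''/f$ and $(1-(f')^2)/f^2$. For the curvature bound it is thus enough to have
\begin{equation}\label{e: ode}
f''\geq-f\qquad\text{and}\qquad f^2+(f')^2\geq1.
\end{equation}

Put $t_1=1/(4k)$. Choose a smooth function $\chi$ with values in $[-1,k^2]$ that equals $k^2$ near $0$ and $-1$ for $t\geq t_1$. Solve $f''=\chi f$ with $f(0)=b$ and $f'(0)=kb$. The function $q=f'/f$ satisfies $q'=\chi-q^2$, so $k/2\leq q\leq k$ on $[0,t_1]$. For $t\geq t_1$ we therefore have
\[
f(t)=E\sin(t-t_1+\alpha)=E\sin(t_*-t),\qquad t_*=\pi+t_1-\alpha,
\]
where $E\geq f(t_1)>b$ and $0<\alpha\leq2/k\leq\delta/4$. In particular, $|t_*-\pi|\leq\delta/4$, the inequalities \eqref{e: ode} hold on $[0,t_*]$, we have $f'>0$ on $[0,1]$, and
\begin{equation}\label{e: wide}
f>b\quad\text{on }(0,\pi-\delta].
\end{equation}

Now we smooth the cone point at $t_*$. Let $\psi\geq0$ be a nonzero smooth function with compact support in $(0,\delta/2)$. For $\lambda\geq0$ solve $v''=(\lambda\psi-1)v$ with $v(0)=0$ and $v'(0)=1$. By Sturm comparison, $v(x)\geq\sin x$ and $v'(x)/v(x)\geq\cot x$ on $(0,\delta/2]$. Hence
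\[
\left(v^2+(v')^2\right)'=2\lambda\psi vv'\geq2\lambda\psi\sin x\cos x\geq0.
\]
The value of $v^2+(v')^2$ at $\delta/2$ is continuous in $\lambda$, equals $1$ at $\lambda=0$, and tends to infinity with $\lambda$. Choose $\lambda$ so that it equals $E^2$. Then $v(x)=E\sin(x-\beta)$ near $\delta/2$, for some $\beta\in[0,\delta/2)$.

Put $T=t_*+\beta$ and redefine $f(t)=v(T-t)$ on $[T-\delta/2,T]$. The resulting function is smooth, satisfies \eqref{e: ode}, and equals $\sin(T-t)$ near $T$, so the metric is smooth at the center. Since $\pi-\delta<T-\delta/2$ and $T<\pi+\delta$, we have (1), (2), and \eqref{e: wide}. Moreover, $f'$ is positive up to its only zero and negative afterwards.

For (3), let $(t,\vartheta)$ be a unit speed geodesic. Its Clairaut constant $\kappa=f^2|\dot\vartheta|$ satisfies $\dot t^2=1-\kappa^2/f^2$. For a chord, $\kappa\leq f(0)=b$. At the maximum of $t$ we then have $f(t)=\kappa\leq b$ or $t=T$. By \eqref{e: wide} this maximum exceeds $\pi-\delta$, so the chord has length at least $2\pi-2\delta$.

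For a closed geodesic in the interior, look at the minimum of $t$. There $\kappa=f(t)>0$ and $0\leq\ddot t=\kappa^2f'/f^3$. So the minimum is on the increasing part of $f$, and $\kappa\geq b\geq1$. The curve $\vartheta$ goes at least once around a great circle, and $f\geq\kappa$ along the geodesic. Its length is thus at least $\int f|\dot\vartheta|\geq2\pi$.
\end{proof}

We call any disc given by Lemma \ref{l: spindle} a $\delta$-spindle.

\subsection{Attaching thin handles}
Let $(W^n,g)$ be admissible, let $1\leq j\leq n$, and let $S\times\bB^{n-j}\subset\partial W$ be an embedding. If $j\geq2$, we take $S=\bS^{j-1}$. If $j=1$, we allow $S$ to be a finite union of $0$-spheres, so that several $1$-handles are attached at once. Let $W'$ be the smooth manifold obtained by attaching the handles. Given $a$, write $S^-=S\times\{0\}\subset N\times\{0\}=\partial W^-$.

\begin{proposition}[Attaching Handles]\label{p: attach}
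Let $\delta\in(0,1)$ and $L\geq\pi$. For every sufficiently small $a>0$ there is an admissible metric on $W'$ with the following properties.
\begin{enumerate}
\item $W'$ contains $(W^-,g)$ and a submanifold $D$ with $\partial D=S$. If $j\geq2$, then $D$ is a $\delta$-spindle. If $j=1$, then $D$ is a union of intervals of length $L$, one for each handle.
\item Each point of $\partial D$ is joined to the corresponding point of $S^-$ by an arc of length $a$, and $W^-\cup D$ is $2a$-dense in $W'$.
\item If $j<n$, then $\inrad(W')\leq\inrad(W)+2a$.
\item If $j\geq2$, then $\ell(W')\geq\min\{\ell(W),2\pi-2\delta\}$.
\item If $j=1$, then a closed geodesic of $W'$ that enters no handle is a closed geodesic of $(W,g)$. Whenever a closed geodesic enters a handle, it runs through it from one end to the other along an arc of length at least $L$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a metric $h$ on $N=\partial W$ that equals $h_S+|dy|^2$ on $S\times\bB^{n-j}$, where $h_S=0$ if $j=1$. Fix $a$, and apply Lemma \ref{l: collar} with $k$ large. On $N\times[a,2a]$ use the coordinate $\rho=k^{-1}e^{-k(r-a/4)}$. Then
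\[
\hat g=\frac{d\rho^2+h}{k^2\rho^2},\qquad e^{-ka}\rho_1\leq\rho\leq\rho_1,\qquad\text{where }\rho_1=k^{-1}e^{-3ka/4}<1.
\]
Over $S\times\bB^{n-j}$ consider the set
\[
Q=\left\{\rho^2+|y|^2<\rho_1^2\right\},
\]
which is a tubular neighborhood of $S$ in $W$. Let $H$ be the hyperbolic space of dimension $n-j$ and curvature $-k^2$, with polar coordinates $(\tau,\xi)$ and with $c=\cosh k\tau$. On the closure of $Q$ substitute
\[
\rho=\frac{\rho_1e^{-kt}}{\cosh k\tau},\qquad y=\rho_1e^{-kt}\tanh(k\tau)\,\xi.
\]
These are Fermi coordinates about a vertical geodesic in the upper half-space. (If $j=n$, there is no $y$, the space $H$ is a point, and $c=1$.) With $b=(k\rho_1)^{-1}=e^{3ka/4}$ we get
\begin{equation}\label{e: Q}
\overline Q=\left\{t\geq0,\ ce^{kt}\leq e^{ka}\right\},\qquad \hat g=g_H+c^2\left(dt^2+b^2e^{2kt}h_S\right).
\end{equation}

If $j\geq2$, let $D$ be the spindle of Lemma \ref{l: spindle} with parameters $\delta,k,b$. If $j=1$, let $D$ be the union of intervals in (1). In both cases let $t$ be the distance to $\partial D$. Then $t$ is smooth and $\Hess t\geq0$ on $\{t\leq1\}$. Fix, independently of $k$, a smooth nondecreasing function $\zeta:[0,\infty)\to[1,2]$ with $\zeta(x)=e^x$ near $0$ and $\zeta(x)=2$ for $x\geq1$. Put $w=\zeta(kt)$ and
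\[
P=\left\{cw\leq e^{ka}\right\}\subset H\times D,\qquad G=g_H+c^2g_D.
\]
For large $k$, the fiber of $P$ over a point of $D$ is a ball about $o$ in $H$, whose radius is positive and at most $a+k^{-1}\log2\leq2a$. Thus $P\cong D\times\bB^{n-j}$.

Near $t=0$ the domain $P$ and the metric $G$ coincide with \eqref{e: Q}. Hence
\[
(W\setminus Q,\hat g)\cup_{\{t=0\}}(P,G)
\]
is a smooth Riemannian manifold with smooth, possibly empty, boundary. The identification of $\{t=0\}$ with $S\times\bB^{n-j}$ preserves the direction $\xi$ of $y$, so it respects the framing. The glued manifold is therefore $W'$.

\begin{claim}\label{cl: adm}
For large $k$, this metric on $W'$ is admissible.
\end{claim}
\begin{proof}[Proof of Claim \ref{cl: adm}]
The bound $\sec\leq1$ follows from Lemmas \ref{l: warped}, \ref{l: collar}, and \ref{l: spindle}. Outside $P$, the boundary is strictly convex by Lemma \ref{l: collar}. Inside $P$, it is the level set $F=e^{ka}$ of $F=cw$. This level is regular, because $c\geq e^{ka}/2>1$ and hence $\partial_\tau F>0$ along it. Let $C_0=\sup|\zeta''|$. Since $\zeta'(kt)$ is nonnegative and vanishes for $t\geq1$,
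\[
\Hess_{g_D}w=k^2\zeta''(kt)\,dt^2+k\zeta'(kt)\Hess t\geq-C_0k^2g_D.
\]
Now $w\leq2$ and $c\,g_D\leq G$, so Lemma \ref{l: warped}(3) gives
\[
\Hess_GF\geq k^2\left(F-C_0-2\right)G.
\]
This is positive definite along $F=e^{ka}$ when $k$ is large.
\end{proof}

We identify $D$ with $\{o\}\times D$, which gives (1). The boundary of $D$ lies at $y=0$, $r=a$, so it is joined to $S^-$ by $r$-lines of length $a$. Points of $P$ are within $2a$ of $D$. A point of the collar outside $Q$ reaches $W^-$ along an $r$-line of length at most $2a$, and this line stays outside $Q$ because $\rho$ increases as $r$ decreases. This proves (2).

If $j<n$, every point of $P$ is within $2a$ of $\partial W'$ along a radial line of $H$. For $x\in W\setminus Q$, take a shortest $g$-path from $x$ to $\partial W$. In the collar it is an $r$-line, so it has the same length for $\hat g$. Following it until it reaches $\partial W'$ or $P$ proves (3).

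Finally, let $\gamma$ be a closed geodesic of $W'$. If it avoids $P\cap\{t>0\}$, then it is a closed geodesic of $(W,\hat g)$, hence of $(W,g)$ by Lemma \ref{l: collar}. If it lies entirely in $P\cap\{t>0\}$, then by Lemma \ref{l: warped}(2) it projects to a closed geodesic in the interior of $D$, since $H$ has no closed geodesics. In the remaining case, each of its maximal arcs in $P\cap\{t>0\}$ projects to a chord of $D$. The projection does not increase length. So (4) follows from Lemma \ref{l: spindle}(3). Item (5) follows because an interval has no closed geodesic and is its own only chord.
\end{proof}

\begin{proposition}\label{p: diam}
In Proposition \ref{p: attach}, suppose that $j\geq2$, that $W$ is connected, and that $S$ is $\eta$-dense in $(W,g)$. Then $\rad(W')\leq\pi+\delta+\eta+3a$ and
\[
\diam(W')\leq\max\left\{\diam(W),\ \pi+\delta+\frac{\diam(W)+\eta}{2}\right\}+5a.
\]
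\end{proposition}
\begin{proof}
Put $\Delta=\diam(W)$. The retraction $W\to W^-$ is $1$-Lipschitz, so $\diam(W^-)\leq\Delta$ and $S^-$ is $\eta$-dense in $W^-$. The center of $D$ is within $T+a$ of every point of $S^-$, hence within $T+a+\eta$ of every point of $W^-\cup D$.

Let $x,x'\in D$ have coordinates $t,t'$, and let $z\in W^-$. We can travel either through the center of $D$ or through $W^-$. This gives
\begin{align*}
d(x,x')&\leq\min\left\{2T-t-t',\ t+t'+2a+\Delta\right\}\leq T+a+\tfrac12\Delta,\\
d(x,z)&\leq\min\left\{2T-t+a+\eta,\ t+a+\Delta\right\}\leq T+a+\tfrac12(\Delta+\eta).
\end{align*}
Both assertions follow, since $T\leq\pi+\delta$ and $W^-\cup D$ is $2a$-dense.
\end{proof}

\subsection{The proofs of Theorems \ref{t: spheres} and \ref{t: handles} and Corollary \ref{c: all}}
A $0$-sphere cannot be made dense, so the $1$-handles are treated separately.

\begin{lemma}\label{l: start}
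Let $M$ be as in Theorem \ref{t: handles}, let $W_0$ be the union of its handles of index at most $1$, and let $\delta\in(0,1)$. Put $\Delta_0=0$ if there are no $1$-handles and $\Delta_0=\pi$ otherwise. Then $W_0$ has an admissible metric with
\[
\ell(W_0)\geq2\pi,\qquad\inrad(W_0)\leq2\delta,\qquad\diam(W_0)\leq\Delta_0+5\delta.
\]
\end{lemma}
\begin{proof}
If there are no $1$-handles, take a Euclidean ball of radius $\delta$.

Otherwise, we first write $W_0$ as two balls together with $1$-handles that each join one ball to the other. For $n\geq3$, move the feet of the $1$-handles by an isotopy so that each handle has one foot in each of two complementary hemispheres. For $n=2$, the manifold $W_0$ is $M$ with a disc removed. Present $M$ by a polygon with the word $x_1\cdots x_mx_1^{-1}\cdots x_m^{-1}$, $m$ even, or with the word $x_1\cdots x_mx_m\cdots x_1$. All vertices of the polygon are identified. So the polygon is a $0$-handle for $W_0$, each pair of sides is a $1$-handle, and again each $1$-handle has one foot in each half of the boundary. In both cases, split the $0$-handle into its two halves, joined by one more $1$-handle.

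Give each of the two balls a Euclidean metric of radius $\delta$, and apply Proposition \ref{p: attach} with $j=1$, $L=\pi$, and $a\leq\delta/6$. The balls have no closed geodesics. A closed geodesic therefore runs through a positive even number of handles, counted with multiplicity, and has length at least $2\pi$. The inradius is at most $\delta+2a$. Finally, $W_0$ has a $2a$-dense subset made of two balls of diameter at most $2\delta$ joined by arcs of length $\pi+2a$. This subset has diameter at most $\pi+2a+4\delta$, so $\diam(W_0)\leq\pi+6a+4\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: handles}]
Fix $\delta\in(0,1)$. Let $W_0\subset W_1\subset\dots\subset W_\mu=M$ be obtained by attaching the handles of index at least $2$ one at a time, with the $n$-handle last. For $i<\mu$, the complement of $W_i$ is built from a ball by attaching the dual handles, which have index at most $n-2$. Hence $\partial W_i$ is connected.

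Start with the metric of Lemma \ref{l: start}. Suppose that $i<\mu$ and that $W_i$ has an admissible metric with
\begin{equation}\label{e: induct}
\ell(W_i)\geq2\pi-2\delta\qquad\text{and}\qquad\inrad(W_i)\leq(i+2)\delta.
\end{equation}
Let $S$ be the next attaching sphere. If $i=\mu-1$, then $S=\partial W_i$. Otherwise $\dim S\geq1$, and $\partial W_i$ is connected and of dimension at least $2$. Choose a finite $\delta$-dense subset of $\partial W_i$, and the same number of distinct points on $S$. An ambient isotopy of $\partial W_i$ carries the second set to the first. It does not change the diffeomorphism type of $W_{i+1}$, and we transport the later handles by the resulting diffeomorphism. So in either case we may assume that $S$ is $\eta$-dense in $W_i$, with $\eta=(i+3)\delta$.

Apply Proposition \ref{p: attach} with $a\leq\delta/5$. We obtain an admissible metric on $W_{i+1}$ that satisfies the first inequality of \eqref{e: induct}, and also the second if $i+1<\mu$.

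Define $\Delta_{i+1}=\pi+\Delta_i/2$, so that
\[
\Delta_i=2\pi-2^{-i}(2\pi-\Delta_0).
\]
This sequence is increasing. By Proposition \ref{p: diam} and induction, there is a constant $C$ depending only on $\mu$ such that $\diam(W_i)\leq\Delta_i+C\delta$ for all $i$, and $\rad(W_\mu)\leq\pi+C\delta$.

Thus $M$ has a metric with $\sec\leq1$ and $\ell(M)\geq2\pi-2\delta$. By Theorem \ref{t: Kli}, $\inj(M)\geq\pi-\delta$. Multiply all lengths by $\pi/(\pi-\delta)>1$. This preserves $\sec\leq1$ and gives
\[
\inj(M)\geq\pi,\qquad\rad(M)\leq\frac{\pi(\pi+C\delta)}{\pi-\delta},\qquad\diam(M)\leq\frac{\pi(\Delta_\mu+C\delta)}{\pi-\delta}.
\]
We have $\Delta_\mu=(2-2^{-\mu})\pi$ if $\Delta_0=\pi$, and $\Delta_\mu=(2-2^{1-\mu})\pi$ if $\Delta_0=0$. Taking $\delta$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: spheres}]
A homotopy sphere of dimension $n\geq5$ is the union of two discs glued by a diffeomorphism of their boundaries \cite[\S9]{Mil2}. It therefore has a handle decomposition with no $1$-handles and $\mu=1$. Theorem \ref{t: handles} gives $\diam(\Sigma)\leq\pi+\eps$.
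\end{proof}

\begin{proof}[Proof of Corollary \ref{c: all}]
Apply Theorem \ref{t: handles} with an error smaller than $\min\{\eps,2^{-\mu}\}\pi$. If $n=2$, then $\mu=1$.
\end{proof}

\section{Manifolds with Convex Boundary}
The construction also applies to manifolds with boundary. No $n$-handle is needed there, and the whole manifold stays thin.

\begin{theorem}\label{t: boundary}
Let $W$ be a compact connected smooth manifold of dimension $n\geq2$ with nonempty boundary, and let $\eps>0$. Then $W$ has a Riemannian metric with strictly convex boundary such that
\[
\sec\leq\eps,\qquad\inrad(W)\leq\eps,\qquad\ell(W)\geq1/\eps.
\]
\end{theorem}
\begin{proof}
Choose a handle decomposition of $W$ with one $0$-handle and $m$ further handles, none of index $n$. Let $\delta\in(0,1)$. Begin with a Euclidean ball of radius $\delta$, and attach the handles one at a time by Proposition \ref{p: attach}, with $L=2\pi$ and $a\leq\delta/2$. The result is an admissible metric with $\ell(W)\geq\pi$ and $\inrad(W)\leq(m+1)\delta$. Multiply all lengths by $\Lambda=\max\{\eps^{-1},\eps^{-1/2}\}$. The three bounds then hold, provided that $\delta$ was chosen with $\Lambda(m+1)\delta\leq\eps$.
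\end{proof}

\end{document}
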